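\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{org}{Organization}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\hX{\widehat{X}}
\def\tQ{\widetilde{Q}}

\title{The loop theorem fails in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a compact $4$-manifold with connected boundary $Y$. The analogue of the loop theorem would say that if $\pi_1(Y)\to\pi_1(X)$ is not injective, then some homotopically essential knot in $Y$ bounds an embedded disk in $X$. We show that this is false, even if $X$ is smooth and the disk is allowed to be wild. There are counterexamples bounded by every lens space other than $S^3$, and by every closed oriented aspherical Seifert or Sol manifold. We also show that $S^3$ is the only closed oriented $3$-manifold all of whose fillings satisfy Stallings' form of the loop theorem. The proof relies on hyperbolization and on intersection numbers in a covering space shaped like a tree.
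\end{abstract}

\maketitle

\section{Introduction}

The \emph{loop theorem} of Papakyriakopoulos \cite{Papa1, Papa2} states that if $F$ is a boundary component of a $3$-manifold $M$ and $\pi_1(F)\to\pi_1(M)$ is not injective, then some essential curve in $F$ bounds an embedded disk in $M$. In 1960, Stallings \cite{Stallings} proved a stronger form: the curve may be chosen outside any given normal subgroup of $\pi_1(F)$ that does not contain the kernel. Equivalently, the kernel is normally generated by boundaries of embedded disks.

The companion result, Dehn's lemma, concerns a \emph{prescribed} curve, and its failure in dimension four is well understood. There are knots in $S^3$ that are not slice \cite{FoxMilnor}. Akbulut \cite{Akbulut} found a knot in the boundary of a contractible $4$-manifold that does not even bound a piecewise linear disk, and Levine \cite{Levine} found one that bounds no such disk in any homology ball. Ray-Ruberman \cite{RayRuberman} showed that the versions of Dehn's lemma for spheres and tori in the boundary of a $4$-manifold also fail.

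In the loop theorem, we are free to choose both the homotopy class and the knot that represents it, so these examples do not apply.

\begin{question}
Let $X$ be a compact $4$-manifold with connected boundary $Y$, and suppose that $\pi_1(Y)\to\pi_1(X)$ is not injective. Must some homotopically essential knot in $Y$ bound an embedded disk in $X$?
\end{question}

\noindent The answer is yes for many familiar manifolds. If $X$ is built from a collar of $Y$ using handles of index at least two, then the attaching circles of the $2$-handles normally generate the kernel. If $Y=S^1\times S^2$ and the map is trivial, then Norman's trick \cite{Norman} produces a disk. Freedman's work gives further cases; see Remark \ref{rem:sharp}. Essential knots that bound disks are the starting point for Klug-Ruppik's construction \cite{KlugRuppik} of null-homotopic knots that are slice in $X$ but not in a collar of $Y$. For contractible $X$, knots of the latter kind are the subject of a question of Akbulut; see \cite{MSWZ} for recent work. To our knowledge, the question above has not been answered in the smooth, piecewise linear, or topological category.

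In this paper, we answer it in all three. Throughout, $3$-manifolds denoted $Y$ are closed, connected, and oriented, and a \emph{filling} of $Y$ is a compact, connected, oriented, smooth $4$-manifold $X$ with $\partial X=Y$. A \emph{disk in $X$} is any continuous injection $D^2\to X$ that sends $\partial D^2$ into $Y$. We do not require it to be locally flat.

\begin{Theorem}
\label{thm:main}
Suppose that $Y\neq S^3$ is modeled on one of the geometries
\[ S^3,\quad \mathbb{E}^3,\quad \mathrm{Nil},\quad \mathrm{Sol},\quad \mathbb{H}^2\times\R,\quad \widetilde{SL}_2(\R). \]
Then $Y$ has a filling $X$ such that $\pi_1(Y)\to\pi_1(X)$ is not injective, but the boundary of every disk in $X$ is null-homotopic in $Y$. If $Y$ is a lens space, then $X$ may be chosen so that $\pi_1(Y)\to\pi_1(X)$ is trivial.
\end{Theorem}

\noindent For Stallings' form of the theorem, we determine exactly which boundaries occur in counterexamples.

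\begin{Theorem}
\label{thm:stallings}
Every $Y\neq S^3$ has a filling $X$ such that the boundaries of disks in $X$ do not normally generate the kernel of $\pi_1(Y)\to\pi_1(X)$.
\end{Theorem}

The obstruction is a form of Wall's self-intersection number \cite{Wall}: distinct lifts of an embedded disk to a covering space are disjoint. It is easy to build a cobordism in which a given loop bounds an immersed disk whose lifts intersect. There are then two difficulties. First, we must cap off the far end of the cobordism without creating spheres that cancel these intersections. For instance, a single $S^2\times S^2$ summand would allow us to apply Norman's trick. Second, we must rule out all relative homotopy classes of disks at once.

Let $L=\gamma_1\cup\dots\cup\gamma_r$ be an oriented link in $Y$. Let $W=W(Y,L)$ be obtained from $Y\times[0,1]$ by attaching, along each $\gamma_i\times\{1\}$, a kinky handle \cite{Casson} whose core has two double points. The framings and the signs of the double points play no role. We identify $Y$ with $Y\times\{0\}$.

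\begin{definition}
\label{defn:kinky}
A \emph{kinky filling} of $(Y,L)$ is a filling $X$ of $Y$ that contains $W$ as a neighborhood of its boundary, and that has a connected covering space $\hX$ with the following properties.
\begin{enumerate}
\item The preimage of $W$ in $\hX$ is a disjoint union of copies $W_0,W_1,\ldots$, each mapping homeomorphically to $W$. We write $Y_k\subset W_k$ for the copy of $Y$.
\item There are paths from $Y_0$ to $Y_k$, one for each $k\geq1$, such that the resulting map
\[ \Big(\bigsqcup_k W_k\Big)\cup(\textup{arcs})\longrightarrow\hX \]
is a homotopy equivalence.
\end{enumerate}
\end{definition}

\noindent In other words, $\hX$ is a wedge of copies of $W$ up to homotopy. The next two propositions resolve the two difficulties.

\begin{proposition}
\label{prop:exists}
Every pair $(Y,L)$ has a kinky filling.
\end{proposition}

\begin{proposition}
\label{prop:obstruction}
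Let $X$ be a kinky filling of $(Y,L)$, and let $N\subset\pi_1(Y)$ be the normal closure of the components of $L$. Then $N$ is the kernel of $\pi_1(Y)\to\pi_1(X)$. Furthermore, let $N'$ be a normal subgroup of $\pi_1(Y)$ containing $N$, with covering space $Y'$, and let $K$ be the boundary of a disk in $X$. If a lift of $K$ to $Y'$ has intersection number zero with every class in $H_2(Y')$, then the conjugacy class of $K$ lies in $[N',N]$.
\end{proposition}

\noindent For example, if $Y$ is a lens space and $L$ generates $\pi_1(Y)$, then we may take $N'=N=\pi_1(Y)$. Since $H_2(Y)=0$ and $[N,N]=1$, every loop in $Y$ is null-homotopic in $X$, but no essential loop bounds a disk.

Proposition \ref{prop:exists} is an application of known techniques. We use Gromov's hyperbolization \cite{Gromov}, in the relative form of Davis-Januszkiewicz-Weinberger \cite{DJW}, and Davis' method of assembling a covering space one chamber at a time \cite{Davis}. To prove Proposition \ref{prop:obstruction}, we record a relative homology class as a finitely supported function on a tree. We then translate the class so that the two supports meet only at an outermost term. The resulting intersection number is, up to sign, the square of the outermost coefficient.

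Our examples have infinite fundamental group, and the argument depends on this. We do not answer the question for smooth disks in simply connected $4$-manifolds, and we do not settle Akbulut's question.

\begin{org}
Section \ref{sec:background} collects the facts we need about intersection numbers, kinky handles, and cube complexes. In Section \ref{sec:numinvts}, we attach integers to a disk in a kinky filling. In Section \ref{sec:comp}, we compute intersection numbers in terms of these integers and prove Proposition \ref{prop:obstruction}. Section \ref{sec:realize} contains the proof of Proposition \ref{prop:exists}, and Section \ref{sec:proof} the proofs of Theorems \ref{thm:main} and \ref{thm:stallings}.
\end{org}

\section{Intersection numbers, kinky handles, and cube complexes}
\label{sec:background}

All homology is singular homology with integer coefficients. In particular, cycles have compact support.

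\subsection{Intersection numbers}
Let $V$ be an oriented smooth $4$-manifold, possibly non-compact, and let $A$ and $A'$ be distinct components of $\partial V$. There is a bilinear intersection pairing
\[ H_2(V,A)\times H_2(V,A')\to\Z,\qquad (\xi,\eta)\mapsto\xi\cdot\eta. \]
We use the following standard properties.
\begin{enumerate}[label=(I\arabic*)]
\item \label{it:disjoint} If $\xi$ and $\eta$ are represented by singular relative cycles with disjoint supports, then $\xi\cdot\eta=0$.
\item \label{it:point} If the supports meet in a single interior point, where they are transverse smooth surfaces with multiplicities $m$ and $n$, then $\xi\cdot\eta=\pm mn$.
\item \label{it:boundary} If $\xi$ is the image of a class $z\in H_2(\partial V)$, then $\xi\cdot\eta=\pm\, z'\cdot\partial\eta$. Here $z'$ is the component of $z$ in $H_2(A')$, and the right side is computed in the $3$-manifold $A'$. The same holds with the roles of $\xi$ and $\eta$ reversed.
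\end{enumerate}
To see \ref{it:boundary}, push $z$ into a collar of $\partial V$ in which $\eta$ is a product.

\subsection{Kinky handles}
\label{subsec:kinky}
A kinky handle is obtained from the $2$-handle $D^2\times D^2$ by self-plumbings. It is a regular neighborhood of its core, which is an immersed disk with one transverse double point for each plumbing. Its boundary is connected and its attaching region is a solid torus. It follows that
\[ \partial W=Y\sqcup M \]
for a closed, connected, orientable $3$-manifold $M$.

Let $B$ be the complex obtained from $Y$ by attaching a $2$-cell along each $\gamma_i$. The cores of the kinky handles, extended by the annuli $\gamma_i\times[0,1]$, define a map $B\to W$, and $W$ deformation retracts onto its image. This map is injective, except that each double point $p$ has two preimages $p^+$ and $p^-$ in the interior of one $2$-cell. Let $B^+$ be obtained from $B$ by attaching an arc from $p^+$ to $p^-$ for each $p$. We call these \emph{kink arcs}. Sending each kink arc to its double point gives a homotopy equivalence
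\begin{equation}
\label{eqn:Bplus}
B^+\to W
\end{equation}
that is the identity on $Y$.

\subsection{Cube complexes}
We need one consequence of hyperbolization.

\begin{theorem}[{\cite[Section 3.4]{Gromov}, \cite[Section 4]{DJ}, \cite[Section 7]{CharneyDavis}}]
\label{thm:hyp}
Let $M$ be a closed, connected, orientable $3$-manifold. There is a finite, connected, non-positively curved cube complex $Q$ with a vertex $v$ such that the link of $v$ is PL homeomorphic to $M$, and $Q\setminus\{v\}$ is an orientable PL $4$-manifold.
\end{theorem}

\noindent Indeed, $M$ bounds a compact oriented triangulated $4$-manifold. Cone off its boundary, as in \cite{DJW}, and apply Gromov's orientation-preserving hyperbolization. This procedure turns a finite simplicial complex into a non-positively curved cube complex and preserves links up to subdivision. We take $v$ to be the cone point and $Q$ to be the component containing it.

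The universal cover $\tQ$ is a locally finite CAT(0) cube complex. Fix a vertex $u_0$, and let $|u|$ denote the distance in the $1$-skeleton from $u_0$ to a vertex $u$. A neighbor $u'$ of $u$ is \emph{descending} if $|u'|<|u|$. We use two standard facts; see, for example, \cite{NibloReeves}.
\begin{enumerate}[label=(C\arabic*)]
\item \label{it:nearest} Each cube has a unique vertex nearest to $u_0$, and each of its other vertices has a descending neighbor in the cube.
\item \label{it:descending} For $u\neq u_0$, the edges joining $u$ to its descending neighbors span a cube of positive dimension.
\end{enumerate}

\section{Numerical invariants of disks}
\label{sec:numinvts}

In this section and the next, $X$ is a kinky filling of $(Y,L)$, we write $G=\pi_1(Y)$, and $N$ is the normal closure of the components of $L$. Thus $\pi_1(B)=G/N$.

Combining Definition \ref{defn:kinky} with \eqref{eqn:Bplus}, we obtain a complex
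\[ E=\Big(\bigsqcup_k B_k^+\Big)\cup(\textup{arcs}) \]
and a homotopy equivalence $E\to\hX$ that is the identity on $\partial\hX=\bigsqcup_k Y_k$. The complex $E$ consists of disjoint copies $B_k$ of $B$ joined by arcs. Hence $\pi_1(\hX)$ is the fundamental group of a graph of groups with vertex groups $G/N$ and trivial edge groups.

\begin{lemma}
\label{lem:kernel}
The kernel of $\pi_1(Y)\to\pi_1(X)$ is $N$.
\end{lemma}

\begin{proof}
The map factors as $G\to\pi_1(B_0)\to\pi_1(\hX)\to\pi_1(X)$. The first map has kernel $N$. The second is the inclusion of a free factor, and the third is induced by a covering, so both are injective.
\end{proof}

Now fix a normal subgroup $N'$ of $G$ containing $N$, and let $\Phi=G/N'$. Let $(B',Y')$ be the corresponding regular cover of $(B,Y)$. Replacing each vertex group $G/N$ by its quotient $\Phi$ defines a quotient $\Gamma$ of $\pi_1(\hX)$. Let
\[ X'\to\hX\qquad\textup{and}\qquad E'\to E \]
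be the regular covers with deck group $\Gamma$. We have a $\Gamma$-equivariant homotopy equivalence $E'\to X'$ that is the identity on $\partial X'$. The group $\Gamma$ preserves the orientation of $X'$.

Collapsing each component of the preimage of $\bigsqcup_k B_k$ to a point turns $E'$ into the Bass-Serre tree $T$ of $\Gamma$ \cite{ScottWall}. For a vertex $w$ of $T$, let $(B_w,Y_w)\cong(B',Y')$ denote the corresponding component. The $Y_w$ are precisely the components of $\partial X'$. The edges of $T$ are the lifts of the arcs of $E$, and we call the lifts of kink arcs \emph{kink edges}. By a \emph{cell}, we mean one of the $2$-cells attached to $Y_w$ to form $B_w$, for some $w$. We orient the cells using the orientation of $L$.

The copies $W_k$ are disjoint in $\hX$, and the points of $X'$ lying over double points correspond bijectively to kink edges. This gives the following description.
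\begin{enumerate}[label=(T)]
\item \label{it:tree} Let $w\neq w'$. The images of $B_w$ and $B_{w'}$ in $X'$ are disjoint unless $w$ and $w'$ are joined by a kink edge. In that case they meet in one point, which is a transverse interior intersection of the two cells containing the ends of that edge.
\end{enumerate}

Fix a vertex $o$ of $T$. Its stabilizer in $\Gamma$ is the deck group of $Y_o\to Y$, which we identify with $\Phi$. Attaching arcs does not change second homology, so
\begin{equation}
\label{eqn:split}
H_2(X',Y_o)\cong H_2(E',Y_o)\cong H_2(B_o,Y_o)\oplus\bigoplus_{w\neq o}H_2(B_w).
\end{equation}
We write $\xi=\sum_w\xi_w$ for the decomposition of a class $\xi\in H_2(X',Y_o)$. The group $H_2(B_w,Y_w)$ is free abelian on the cells of $B_w$.

\begin{definition}
For a cell $D$ of $B_w$, let $a_D(\xi)\in\Z$ be the coefficient of $D$ in the image of $\xi_w$ in $H_2(B_w,Y_w)$.
\end{definition}

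\noindent Only finitely many of these integers are non-zero. They satisfy $a_{hD}(h\xi)=a_D(\xi)$ for $h\in\Phi$, and
\begin{equation}
\label{eqn:boundary}
\partial\xi=\sum_{D\subset B_o}a_D(\xi)\,[\partial D]\in H_1(Y_o).
\end{equation}

Let $f\colon D^2\to X$ be a disk with boundary $K$. Since $X'\to X$ is a covering, $f$ has a lift $\Delta\colon D^2\to X'$ with boundary in $Y_o$. It determines a class $[\Delta]\in H_2(X',Y_o)$, and $\partial[\Delta]$ is the class of a lift of $K$. The following lemma is the only place where we use that $f$ is injective.

\begin{lemma}
\label{lem:disjoint}
Let $\xi=\alpha[\Delta]$, where $\alpha\in\Z[\Phi]$. Then $\xi\cdot g\xi=0$ for every $g\in\Gamma$ with $go\neq o$.
\end{lemma}

\begin{proof}
Suppose that two lifts $\Delta_1$ and $\Delta_2$ of $f$ satisfy $\Delta_1(x)=\Delta_2(y)$. Then $x=y$ because $f$ is injective, and so $\Delta_1=\Delta_2$ by uniqueness of lifts. Hence the translates of $\Delta$ by distinct elements of $\Gamma$ are disjoint. The class $\xi$ is a combination of translates by elements of $\Phi$, while $g\xi$ is a combination of translates by elements of $g\Phi\neq\Phi$. The lemma follows from \ref{it:disjoint}.
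\end{proof}

\begin{lemma}
\label{lem:hurewicz}
If $a_D([\Delta])=0$ for every cell $D$ of $B_o$, then the conjugacy class of $K$ lies in $[N',N]$.
\end{lemma}

\begin{proof}
Since $T$ is a tree, there is a retraction $E'\to B_o$ that collapses each branch at $o$ to the point where it is attached. On homology, it induces the projection onto the first summand of \eqref{eqn:split}. Let $\delta$ be the image of $\Delta$ under
\[ \pi_2(X',Y_o)\cong\pi_2(E',Y_o)\to\pi_2(B_o,Y_o). \]
Then $\partial\delta\in\pi_1(Y_o)=N'$ represents the conjugacy class of $K$, and by hypothesis $\delta$ maps to zero in $H_2(B_o,Y_o)$.

The pair $(B_o,Y_o)$ is $1$-connected. By the relative Hurewicz theorem \cite[Theorem 4.37]{Hatcher}, $\delta$ lies in the normal subgroup generated by the elements $(n\cdot x)x^{-1}$, where $n\in N'$ and $x\in\pi_2(B_o,Y_o)$. The boundary of such an element is the commutator of $n$ and $\partial x$. Moreover, $\partial x$ lies in the kernel of $\pi_1(Y_o)\to\pi_1(B_o)$, which is $N$. Hence $\partial\delta\in[N',N]$, and this subgroup is normal in $G$.
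\end{proof}

\section{Computations}
\label{sec:comp}

We now show that a class with a non-zero coefficient must intersect one of its translates.

\begin{proposition}
\label{prop:extremal}
Let $\xi\in H_2(X',Y_o)$, and suppose that $\partial\xi$ has intersection number zero with every class in $H_2(Y_o)$. If the coefficients of $\xi$ are not all zero, then there are a cell $D$ and an element $g\in\Gamma$ such that $go\neq o$ and
\[ \xi\cdot g\xi=\pm\, a_D(\xi)^2\neq0. \]
\end{proposition}

Fix $\xi$ as in the proposition. Call a vertex $w$ \emph{occupied} if $a_D(\xi)\neq0$ for some cell $D$ of $B_w$. Let $S$ be the smallest subtree of $T$ that contains $o$ and all of the occupied vertices. It is finite. Let
\[ \xi_S=\sum_{w\in S}\xi_w. \]
We first show that the remaining terms of $\xi$ can be ignored.

\begin{lemma}
\label{lem:truncate}
If $go\neq o$, then $\xi\cdot g\xi=\xi_S\cdot g\xi_S$.
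\end{lemma}

\begin{proof}
If $w\notin S$, then $\xi_w\in H_2(B_w)$ maps to zero in $H_2(B_w,Y_w)$, so it comes from $H_2(Y_w)$. Thus $z=\xi-\xi_S$ comes from $H_2(\partial X')$. We have
\[ \xi\cdot g\xi=\xi_S\cdot g\xi_S+\xi_S\cdot gz+z\cdot g\xi. \]
By \ref{it:boundary}, the second term is, up to sign, the intersection number of $\partial\xi_S=\partial\xi$ with a class in $H_2(Y_o)$. Similarly, the third is the intersection number of $g\,\partial\xi$ with a class in $H_2(Y_{go})=gH_2(Y_o)$. Both vanish by hypothesis.
\end{proof}

The next lemma is the reason for giving each kinky handle two double points.

\begin{lemma}
\label{lem:leaf}
There are a cell $D$ with $a_D(\xi)\neq0$, an element $g\in\Gamma$, and a kink edge $e$ from $D$ to $gD$, such that $S$ and $gS$ lie in different components of the complement of the interior of $e$ in $T$.
\end{lemma}

\begin{proof}
Let $w$ be an occupied vertex at the greatest distance from $o$, and let $D$ be a cell of $B_w$ with $a_D(\xi)\neq0$. The tree $S$ is the union of the geodesics from $o$ to the occupied vertices. Hence at most one edge of $S$ is incident to $w$.

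The cell $D$ covers a $2$-cell of $E$, which has two double points. Each double point $p$ gives two kink edges incident to $w$: one begins at the lift of $p^+$ in $D$, and the other ends at the lift of $p^-$ in $D$. Edges coming from different double points are distinct. We may therefore choose $p$ so that neither of its two edges lies in $S$.

Let $e$ be the edge that begins at the lift of $p^+$ in $D$. It ends at the lift of $p^-$ in $gD$ for some $g\in\Gamma$, so it joins $w$ to $gw$. Then $g^{-1}e$ is the edge that ends at the lift of $p^-$ in $D$. By the choice of $p$, neither $e$ nor $g^{-1}e$ lies in $S$; that is, $e$ lies in neither $S$ nor $gS$. Since $S$ is connected and contains $w$, while $gS$ is connected and contains $gw$, they lie on opposite sides of $e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extremal}]
Let $D$, $g$, and $e$ be given by Lemma \ref{lem:leaf}. Then $S$ and $gS$ are disjoint, so $go\neq o$. Moreover, $e$ is the only edge of $T$ joining a vertex of $S$ to a vertex of $gS$.

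The class $\xi_S$ is represented by the sum of $\sum_{D'}a_{D'}(\xi)D'$ and a $2$-chain in $\bigcup_{w\in S}Y_w$. This cycle is supported in the image of $\bigcup_{w\in S}B_w$. By \ref{it:tree}, it meets its translate by $g$ in exactly one point, where $D$ crosses $gD$. The multiplicity of $D$ in the first cycle and the multiplicity of $gD$ in the second are both $a_D(\xi)$. By Lemma \ref{lem:truncate} and \ref{it:point},
\[ \xi\cdot g\xi=\xi_S\cdot g\xi_S=\pm\, a_D(\xi)^2. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
The first statement is Lemma \ref{lem:kernel}. The cover $Y'\to Y$ is regular, so if one lift of $K$ has intersection number zero with all of $H_2(Y')$, then every lift does. Thus $\xi=[\Delta]$ satisfies the hypothesis on $\partial\xi$ in Proposition \ref{prop:extremal}. By that proposition and Lemma \ref{lem:disjoint}, all of the coefficients of $[\Delta]$ vanish. Now apply Lemma \ref{lem:hurewicz}.
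\end{proof}

When $Y$ has positive first Betti number, we will use the following variant.

\begin{lemma}
\label{lem:betti}
Let $\varphi\colon G\to\Z$ be a homomorphism and $\gamma\in G$ an element with $\varphi(\gamma)=1$. Suppose that $L$ is a knot representing $\gamma^2$. If $K$ bounds a disk in $X$, then $\varphi(K)$ is divisible by four.
\end{lemma}

\begin{proof}
Take $N'=\varphi^{-1}(2\Z)$, so that $\Phi=\{1,h\}$. Then $B_o$ has two cells, $D$ and $hD$. The deck transformation $h$ acts on $H_1(Y_o)$ through conjugation by $\gamma$, which fixes $\gamma^2$. Hence $\partial D$ and $\partial(hD)$ represent the same class $\kappa$, and $h\kappa=\kappa$.

Let $m$ and $n$ be the coefficients of $D$ and $hD$ in $[\Delta]$. By \eqref{eqn:boundary}, we have $\partial[\Delta]=(m+n)\kappa$. Thus $\xi=(1-h)[\Delta]$ satisfies $\partial\xi=0$. By Lemma \ref{lem:disjoint} and Proposition \ref{prop:extremal}, all of the coefficients of $\xi$ vanish. In particular, $m-n=a_D(\xi)=0$. Projecting $\partial[\Delta]$ to $Y$ gives
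\[ \varphi(K)=(m+n)\,\varphi(\gamma^2)=4m. \qedhere \]
\end{proof}

\section{Constructing the fillings}
\label{sec:realize}

In this section, we prove Proposition \ref{prop:exists}. Recall that $\partial W=Y\sqcup M$, and let $Q$ and $v$ be given by Theorem \ref{thm:hyp}. Removing a small open cone neighborhood of $v$ from $Q$ leaves a compact, connected, orientable PL $4$-manifold $Z$ with boundary $M$. Every PL $4$-manifold is smoothable, so
\[ X=W\cup_M Z \]
is a smooth manifold. It is orientable because $M$ is connected, and we orient it so that it is a filling of $Y$.

Collapsing $W$ to a point gives a map $X\to Q$. Let $\hX\to X$ be the pullback of the universal cover $\tQ\to Q$. Concretely, $\hX$ is obtained from $\tQ$ by replacing a small cone about each lift of $v$ with a copy of $W$. It is connected and satisfies the first condition of Definition \ref{defn:kinky}.

For a vertex $u$ of $\tQ$, let $C(u)$ be the closed star of $u$ in the first cubical subdivision. Thus $C(u)$ consists of the points, in cubes containing $u$, whose coordinates all differ from those of $u$ by at most $1/2$. It is a cone on the link of $u$, and these cones cover $\tQ$. Choose $u_0$ to be a lift of $v$, and list the vertices as $u_0,u_1,\ldots$ so that $|u_n|$ is non-decreasing. The following is the cubical version of an argument from \cite{Davis}.

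\begin{lemma}
\label{lem:chambers}
For each $n\geq1$, the set
\[ A_n=C(u_n)\cap\bigcup_{m<n}C(u_m) \]
is contractible.
\end{lemma}

\begin{proof}
Write $u=u_n$. For a point $x\in\tQ$, the vertices $u'$ with $x\in C(u')$ are the vertices of a cube $c_x$. Namely, $c_x$ is the face of the smallest cube containing $x$ that is obtained by rounding each coordinate of $x$ other than $1/2$.

Suppose that $x\in A_n$. Then $c_x$ contains $u$ and another vertex that is no farther from $u_0$. By \ref{it:nearest}, $c_x$ contains a descending neighbor of $u$. Conversely, each descending neighbor precedes $u$ in the list. Hence
\[ A_n=\bigcup_{u'}\big(C(u)\cap C(u')\big), \]
where $u'$ ranges over the descending neighbors of $u$.

Consider a non-empty set of descending neighbors. By \ref{it:descending}, the edges joining them to $u$ span a cube $c$. The intersection of the corresponding sets $C(u)\cap C(u')$ is $\{x\mid c\subset c_x\}$, which is a cone with apex the center of $c$. Thus $A_n$ is a finite non-empty union of subcomplexes, and the intersection of any non-empty collection of them is contractible. By the nerve lemma, $A_n$ is contractible.
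\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exists}]
Let $C_n\subset\hX$ be the subset corresponding to $C(u_n)$. If $u_n$ is not a lift of $v$, then $C_n=C(u_n)$ is contractible. If $u_n$ is a lift of $v$, then $C_n$ is the union of one of the copies $W_k$ with a collar $M\times[0,1]$, so it deformation retracts onto $W_k$. We number the copies so that $W_0\subset C_0$.

Let $\hX_n=C_0\cup\dots\cup C_n$. The cones that we replaced are disjoint from the sets $A_n$, so
\[ \hX_n=\hX_{n-1}\cup_{A_n}C_n. \]
Join $\hX_{n-1}$ and a disjoint copy of $C_n$ by an arc connecting the two copies of a point of $A_n$. By Lemma \ref{lem:chambers}, the map from this space to $\hX_n$ is a homotopy equivalence. If $C_n$ is contractible, it follows that the inclusion $\hX_{n-1}\to\hX_n$ is a homotopy equivalence. Otherwise, we slide one end of the arc to $Y_0$ within $\hX_{n-1}$, and the other end to $Y_k$ within $C_n$. This gives a path from $Y_0$ to $Y_k$ for which
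\[ (\hX_{n-1}\sqcup W_k)\cup(\textup{arc})\to\hX_n \]
is a homotopy equivalence.

By induction, the map in Definition \ref{defn:kinky} determined by these paths is an increasing union of homotopy equivalences with targets $\hX_n$. It therefore induces isomorphisms on all homotopy groups, and so is a homotopy equivalence by Whitehead's theorem.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:stallings}}
\label{sec:proof}

It remains to choose the subgroups $N$ and $N'$ of $G=\pi_1(Y)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that $G$ has a non-trivial, finitely generated, abelian normal subgroup $N$ such that the intersection pairing $H_1(Y')\times H_2(Y')\to\Z$ of the corresponding cover vanishes. We refer to \cite{Scott} for the facts about geometric $3$-manifolds used here.
\begin{itemize}
\item Suppose that $Y$ is spherical. If $G$ is cyclic, let $N=G$. Otherwise, $G\subset SO(4)$ has even order. The only involution in $SO(4)$ that acts freely on $S^3$ is $-I$, so we may let $N=\{\pm I\}$. In both cases $Y'$ is a lens space, and $H_2(Y')=0$.
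\item Suppose that $Y$ is modeled on $\mathbb{E}^3$, $\mathrm{Nil}$, $\mathbb{H}^2\times\R$, or $\widetilde{SL}_2(\R)$. Then $Y$ is an aspherical Seifert manifold, and a regular fiber generates an infinite cyclic normal subgroup $N$. The cover $Y'$ is homotopy equivalent to a circle, so $H_2(Y')=0$.
\item Suppose that $Y$ is modeled on $\mathrm{Sol}$. Then $Y$ is a torus bundle, or the union of two twisted $I$-bundles along a torus. The torus carries a normal subgroup $N\cong\Z^2$, and $Y'=T^2\times\R$. Any two cycles in $Y'$ can be separated by a translation, so the pairing vanishes.
\end{itemize}

Let $L$ be a link whose components represent generators of $N$, and let $X$ be a kinky filling of $(Y,L)$, which exists by Proposition \ref{prop:exists}. Apply Proposition \ref{prop:obstruction} with $N'=N$. The kernel of $\pi_1(Y)\to\pi_1(X)$ is $N\neq1$, and it is all of $G$ when $Y$ is a lens space. The boundary of every disk in $X$ lies in $[N,N]=1$.
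\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stallings}]
First suppose that $b_1(Y)>0$. Choose $\varphi$, $\gamma$, and $L$ as in Lemma \ref{lem:betti}, and let $X$ be a kinky filling of $(Y,L)$. The normal subgroup $\varphi^{-1}(4\Z)$ contains the boundary of every disk in $X$, but it does not contain the element $\gamma^2$ of the kernel.

Now suppose that $b_1(Y)=0$, so that $H_2(Y)=0$. We claim that $G$ has a finite quotient $P$ with non-trivial center. If $H_1(Y)\neq0$, take $P=H_1(Y)$. Otherwise, $Y$ is an integer homology sphere other than $S^3$. Zentner \cite{Zentner} showed that every such manifold has an irreducible representation $G\to SL_2(\C)$. The image lies in $SL_2(R)$ for a finitely generated ring $R\subset\C$ containing $1/2$. The maximal ideals of $R$ have finite residue fields and zero intersection. Reducing modulo a suitable one gives a non-trivial quotient $P\subset SL_2(\F_q)$ of $G$, with $q$ odd. The group $P$ is perfect, so it has even order by the Feit-Thompson theorem. The only involution in $SL_2(\F_q)$ is $-I$, which is central. This proves the claim.

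Let $N$ be the preimage in $G$ of the center of $P$. It has finite index, so it is finitely generated. The image of $[G,N]$ in $P$ is trivial and the image of $N$ is not, so $[G,N]\neq N$. Let $L$ represent generators of $N$, and let $X$ be a kinky filling of $(Y,L)$. By Proposition \ref{prop:obstruction} with $N'=G$, the kernel is $N$, while the boundary of every disk in $X$ lies in the normal subgroup $[G,N]$.
\end{proof}

\begin{remark}
\label{rem:sharp}
We close with a comment, not used above, on the hypothesis of Theorem \ref{thm:main}. Suppose that $\pi_1(Y)$ has no non-trivial abelian normal subgroup, as happens when $Y$ is hyperbolic. Then a non-trivial kernel is not solvable, so it contains non-trivial symmetric iterated commutators of every depth. Each of these is represented by a knot that bounds a capped grope whose body is embedded in a collar of $Y$ and whose caps lie outside the collar. If $\pi_1(X)$ is good, then the disk embedding theory of Freedman-Quinn \cite{FreedmanQuinn} gives a locally flat disk. Thus, extending Theorem \ref{thm:main} to such $Y$ would require a fundamental group that is not good.
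\end{remark}

\end{document}
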